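\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\al{\alpha}
\def\de{\delta}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\dd{{\mathrm d}}
\def\e{{\mathrm e}}
\def\ii{{\mathrm i}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\CC{{\mathcal C}}
\def\I{{\mathcal I}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title[Sparse systems solved from infinity]{Sparse polynomial systems solved
from infinity: degenerating toric metrics, average complexity and mixed cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

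\begin{abstract}
We follow the zeros of $n$ Laurent polynomials in $n$ variables, with arbitrary
supports and random coefficients, along a tropical degeneration, and let a toric
metric degenerate at the same speed. This shows that their mean condition at
time $s$ is $O(s^{-1}\log s)$, so that the tropical limit is only polynomially
many Newton steps away.

We deduce that all zeros can be computed in expected time equal to their number
times a polynomial in the sparse input size. When the Newton polytopes are
homothetic, one zero can be computed in expected polynomial time. This solves the
all-zeros form of the sparse analogue of Smale's 17th problem for arbitrary
supports, and its one-zero form for all unmixed systems.

The starting points come from a deterministic algorithm which finds the mixed
volume, and all mixed cells of a suitable lift, in time linear in the mixed
volume and polynomial in the input size.
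\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Rescaling the coefficients of a sparse polynomial system exponentially, one can
push its zeros close to those of binomial systems. We ask how expensive it is to
follow the zeros back from this limit. The deformation has been a standard
numerical method since \cite{HS,VVC}, but we know of no polynomial bound on its
cost. The idea of a moving metric comes from Baier, Florentino, Mour\~ao and Nunes \cite{BFMN},
who study such families of hypersurfaces while the ambient toric metric
degenerates along with them.

Let $A_1,\dots,A_n\subset\Z^n\cap[-D,D]^n$, with $D\geq2$, and consider the system
\begin{equation}\label{system}
 \sum_{a\in A_i}f_{ia}\,w^a=0,\qquad i=1,\dots,n,\qquad w\in(\C^*)^n .
\end{equation}
It has $S=\sum|A_i|$ terms, so its size is polynomial in $S$ and $\log D$. For
generic coefficients it has $V=\MV(P_1,\dots,P_n)$ zeros \cite{Be}, where $P_i$
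is the convex hull of $A_i$ and the mixed volume is normalized by
$\MV(P,\dots,P)=n!\Vol P$. We assume $V>0$. Our results are the following.

\renewcommand{\labelenumi}{\bf\arabic{enumi}.}
\begin{enumerate}
\item In Theorem \ref{thall}, we compute all zeros of a random system
(\ref{system}) at a polynomial average cost per zero, whatever the supports.
\item Theorem \ref{thone} gives one zero in polynomial average time when the
$P_i$ are homothetic, although $V$ may be exponentially large.
\item Both rest on Theorem \ref{thcond}, a decay estimate for the mean condition
of the zeros along the degeneration.
\item In Theorem \ref{thcells}, we compute the tropical limit itself at a
polynomial cost per zero.
\end{enumerate}
We now give the precise statements and their background.

\subsection{Smale's 17th problem for sparse systems}

Smale \cite{Sm} asked whether one zero of a dense system can be approximated in
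average polynomial time. Beltr\'an and Pardo \cite{BP} did this with a randomized
algorithm, B\"urgisser and Cucker \cite{BC} gave a smoothed analysis and a nearly
polynomial deterministic algorithm, and Lairez \cite{La} a polynomial
deterministic one. These works, like their extension to structured systems in
\cite{BCL}, rely on unitary invariance, which is lost when the supports are
prescribed.

Malajovich \cite{Ma1} posed the sparse problem, both for one zero and for all
zeros with one process per zero. Condition numbers of random sparse systems were
estimated in \cite{MR}, and the cost of continuation on toric varieties was
bounded by a condition length in \cite{Ma1,Ma2}. The expected cost obtained in
\cite{Ma2} presupposes a solved start system, and depends on the mixed area and
the facet gap of the supports, which are not polynomially controlled by the input
size. The symbolic algorithm of \cite{JMSW} has a cost involving the product of
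$V$ with a second mixed volume.

We use a real number machine in which arithmetic operations, comparisons, the
complex exponential and logarithm, and drawing a uniform number from $[0,1]$ have
unit cost. For $\rho\geq1$ and $H\geq2$, we call the coefficients
\emph{$(\rho,H)$-random} if the $2S$ variables $\log|f_{ia}|$ and $\arg f_{ia}$
are independent, have densities at most $\rho$, and
$\E\big|\log|f_{ia}|\big|\leq H$. The symbol $\poly$ stands for a polynomial with
absolute degree and coefficients. In particular, $n$ is not fixed.

\begin{thm}\label{thall}
There is a randomized algorithm whose input is a system (\ref{system}) and a
number $\ep\in(0,\frac14)$, with the following property. For arbitrary supports
and $(\rho,H)$-random coefficients, it almost surely halts and returns the
logarithms of the coordinates of all $V$ zeros with error at most $\ep$. Its
expected cost is at most
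\[
 V\cdot\rho^2\poly\big(S,\log D,\log H,\log\log(1/\ep)\big).
\]
\end{thm}

\begin{thm}\label{thone}
If $P_1,\dots,P_n$ are positively homothetic, one zero can be computed in the
same sense at expected cost
$\rho^2\poly\big(S,\log D,\log H,\log\log(1/\ep)\big)$.
\end{thm}

\begin{rem}
Independent centered complex Gaussians with arbitrary variances $\si_{ia}^2>0$
are $(1,H)$-random for $H=2+\max|\log\si_{ia}|$. If each coefficient of a fixed
system is multiplied by an independent factor $\e^{\eta G}$, with $G$ a standard
complex Gaussian and $\eta\leq1$, then $\rho=O(1/\eta)$. Thus the theorems also
give smoothed bounds. The algorithms need not know $\rho$ or $H$.
\end{rem}

\begin{rem}
The factor $V$ in Theorem \ref{thall} is the length of the output, so it cannot
be improved. Theorem \ref{thone} covers all unmixed systems ($A_1=\dots=A_n$), as
well as dense systems of any degrees. We do not obtain one zero in polynomial
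time for arbitrary polytopes; see Section \ref{other}.
\end{rem}

\subsection{Degenerating metrics and the condition of zeros}

In \cite{BFMN}, the hypersurfaces $\sum_m a_m\e^{-sv(m)}w^m=0$ are viewed in the
toric metrics with symplectic potentials $g_P+\varphi+s\psi$. These metrics
stretch over a logarithmic range proportional to $s$ while their volume stays
fixed, and the amoebas converge inside the moment polytope. Our metrics are
similar: they have a neck whose length grows with the
degeneration, and an area which does not grow correspondingly. By Bernstein's
theorem, the mean square velocity of the zeros under a change of one coefficient
is controlled by the area alone. We can therefore choose a different metric at
each time $s$.

In Section \ref{prelim} we define \emph{balanced weights} $\la_i\geq1$, which play
the role of the degrees of the equations, and we set $\Lambda=\max\la_i$. We also
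define a condition number $\Gamma$ of a regular zero, such that $1/(S\Gamma)$ is,
up to a constant, an admissible step size for continuation.

\begin{thm}\label{thcond}
Let the weights be balanced, $s\geq0$ and $\varrho\geq1$. Suppose that the
variables $\log f_{ia}\in\C/2\pi\ii\Z$ are independent, with densities at most
$\varrho/(1+s\la_i)$. Then
\[
 \E\sum_{\rm regular\ zeros}\Gamma\ \leq\ 63\,\varrho\,S^4\,V\,
 \frac{\log(2+\Lambda s)}{s+1/\Lambda}.
\]
\end{thm}

The hypothesis holds at time $s$ of a degeneration in a random direction. The
integral of the right hand side up to time $T$ grows like $\log^2T$, so
exponentially long times are affordable. Bounding the number of steps by an
integral of a condition number is an idea of Shub \cite{Sh}. Averaging that
integral over all zeros is the scheme of \cite{BP,BC}, and normalizing the terms
at the current zero is close to the renormalization of \cite{Ma2}.

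\subsection{Mixed cells}

The binomial systems in the limit are indexed by the mixed cells of the direction
of degeneration, also called the \emph{lift} \cite{HS}. Malajovich \cite{Ma0} and
Jensen \cite{Je} enumerate these cells by walking along tropical curves. The bound
in \cite{Ma0} involves quermassintegrals, which can be much larger than $V$. We
also walk along tropical curves, and observe that one of them is always small.

\begin{thm}\label{thcells}
A deterministic algorithm computes, from the supports and in
$V\cdot\poly(S,\log D)$ bit operations, the mixed volume $V$, a generic integral
lift with all its mixed cells, and balanced weights. The lift and the weights
have bit length $\poly(S,\log D)$.
\end{thm}

\section{Preliminaries and notation}\label{prelim}

We index the terms by $\I=I_1\sqcup\dots\sqcup I_n$, where $\al\in I_i$ has
exponent $a_\al\in A_i$ and coefficient $\e^{c_\al}$. If $S=2n$, the system is
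binomial and is solved directly as in Section \ref{start}, so we assume $S>2n$.
Let $\CC=\C/2\pi\ii\Z$. For $c\in\C^\I$ and $z\in\CC^n$ put
$y_\al=c_\al+\langle a_\al,z\rangle$, and let
\[
 \Sigma=\Big\{(c,z):\ \sum_{\al\in I_i}\e^{y_\al}=0\ \text{ for all }i\Big\}.
\]
This is a complex manifold of dimension $S$. A point of $\Sigma$ is
\emph{regular} if the Jacobian of the equations in $z$ is invertible.
Equivalently, the projection to $c$ is a local biholomorphism there.

The \emph{Cayley matrix} has the columns $\hat a_\al=(a_\al,e_i)\in\Z^{2n}$,
$\al\in I_i$, where $e_i$ is the $i$-th unit vector. The number $Q=(2nD)^{2n}$
bounds its minors, the minors of matrices of differences of exponents, and all
mixed volumes formed from the $P_i$.

\subsection{Mixed volumes and balanced weights}

Bernstein's theorem \cite{Be} says that, for any coefficients, the number of
isolated zeros in $(\C^*)^n$ is at most the mixed volume of any polytopes
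containing the supports. We also use two standard facts \cite[Ch.~5]{Sc}. A mixed
volume is positive if and only if the sum of any $m$ of its entries has dimension
at least $m$. If $m$ of its entries lie in a rational subspace of dimension $m$,
it is the product of their mixed volume in that subspace and the mixed volume of
the other entries in the quotient, each taken with respect to the induced lattice.

Let $V_{ij}$ be the mixed volume obtained from $V$ by replacing $P_i$ with $P_j$.
In particular, $V_{ii}=V$.

\begin{dfn}
Weights $\la_1,\dots,\la_n\geq1$ are balanced if $\la_iV_{ij}\leq2\la_jV$ for all
$i,j$.
\end{dfn}

\begin{lem}\label{fenchel}
If $V_{ij}>0$ for some $i$ and all $j$, then the weights $\la_j=V_{ij}$ are
balanced.
\end{lem}
\begin{proof}
We need $V_{ij}V_{jk}\leq2VV_{ik}$, which is clear for $j=i$. For $j\neq i$, write
$(A,B)$ for the mixed volume of $A$, $B$ and the $P_m$ with $m\neq i,j$. Fenchel's
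inequality (see \cite[\S7.4]{Sc}) states that $(A,A)(B,C)\leq2(A,B)(A,C)$ for all
compact convex sets $A,B,C$. Take $A=P_j$, $B=P_i$ and $C=P_k$.
\end{proof}

Given weights, we use the following norm on $\C^\I$, and its dual on linear forms:
\[
 \|\xi\|=\max_i\max_{\al\in I_i}\frac{|\xi_\al|}{\la_i},\qquad
 \|g\|=\sum_i\sum_{\al\in I_i}\la_i\Big|\frac{\partial g}{\partial\xi_\al}\Big| .
\]

\subsection{Lifts and their cells}\label{lifts}

A \emph{basis} $\si$ is a choice of pairs $\{\al_i,\al_i'\}\subset I_i$ such that
the vectors $b_i=a_{\al_i'}-a_{\al_i}$ are independent. Its \emph{multiplicity} is
$|\det(b_1,\dots,b_n)|$. Define linear maps $w_\si$ and $g_\al$ on $\C^\I$ by
\begin{align*}
 \xi_{\al_i'}-\xi_{\al_i}+\langle b_i,w_\si(\xi)\rangle&=0 &&(1\leq i\leq n),\\
 \xi_\al-\xi_{\al_i}+\langle a_\al-a_{\al_i},w_\si(\xi)\rangle&=g_\al(\xi)
 &&(\al\in I_i\setminus\si).
\end{align*}
The coefficients of $g_\al$ form the linear relation between $\hat a_\al$ and the
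columns in $\si$, normalized to have coefficient $1$ at $\al$. By Cramer's rule,
$1\leq\|g_\al\|\leq SQ\Lambda$.

For a lift $v\in\R^\I$ and $x\in\R^n$, a term of $I_i$ is \emph{active at $x$} if
it maximizes $\langle a_\al,x\rangle-v_\al$ over $I_i$. A basis $\si$ is a
\emph{mixed cell} of $v$ if $g_\al(v)>0$ for all $\al\notin\si$. Equivalently,
$\si$ is the set of terms active at $x=-w_\si(v)$. Its \emph{margin} is
$\min_\al g_\al(v)/\|g_\al\|$. If $v$ is integral, then $g_\al(v)\geq1/Q$, so that
\begin{equation}\label{margin}
 \text{every mixed cell of }v/\|v\|\text{ has margin at least }
 (SQ^2\Lambda\|v\|)^{-1}.
\end{equation}

The lift is \emph{generic} if, at each $x$, the columns $\hat a_\al$ of the active
terms are independent. In that case $V$ is the sum of the multiplicities of the
mixed cells. More generally, a mixed volume of the $P_i$, with repetitions
allowed, is the sum over $x\in\R^n$ of the same mixed volume of the convex hulls of
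the exponents active at $x$ \cite{HS}.

Numbering the terms $1,\dots,S$ defines the \emph{lexicographic lift}
$v_\al=(3Q)^\al$. A minimal linear relation between the $\hat a_\al$ can be
written with integer coefficients $|m_\al|\leq Q$. Hence $\sum m_\al v_\al$ is
non-zero and has the sign of the last non-zero $m_\al$. Since this sum would
vanish for a relation between active terms, lexicographic lifts are generic. The
argument allows repeated exponents, and uses only that the maximal minors of the
Cayley matrix are at most $Q$.

\subsection{A family of toric metrics and a condition number}

For two terms $\al\neq\al'$ of the same equation, $Y=y_\al-y_{\al'}$ maps $\Sigma$
to $\CC$, the open orbit of $\mathbb P^1$. A toric metric on $\CC$ has the form
$\phi(\re Y)|\dd Y|^2$, and area $2\pi\int\phi$. On $\mathbb P^1$, the ray of
\cite{BFMN} with quadratic $\psi$ spreads a fixed area almost evenly over a neck
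whose length is proportional to $s$. We need all dyadic lengths up to a given
$L\geq1$ at once, and use
\begin{equation}\label{phi}
 \phi_L(y)=\min\Big\{\frac1{1+|y|},\frac L{(1+|y|)^2}\Big\},\qquad
 \int_\R\phi_L=2+2\log L .
\end{equation}

At a regular point $p=(c,z)$, let $\dot z:\C^\I\to\C^n$ be the derivative of the
zero with respect to $c$, and put
$\dot y_\al(\xi)=\xi_\al+\langle a_\al,\dot z(\xi)\rangle$. Thus
$\dd Y=\dot y_\al-\dot y_{\al'}$, and $\dot z$ is characterized by
\begin{equation}\label{linear}
 \sum_{\al\in I_i}\e^{y_\al}\dot y_\al=0,\qquad i=1,\dots,n .
\end{equation}
The \emph{depth} of $\al\in I_i$ is
$\ell_\al=1+\max_{\beta\in I_i}\re(y_\beta-y_\al)\geq1$. We set
\[
 \kappa_i=\max_{\al,\al'\in I_i}
 \frac{\|\dot y_\al-\dot y_{\al'}\|}{\max(\ell_\al,\ell_{\al'})},\qquad
 \Gamma(p)=\max_i\Big(\kappa_i+\frac{\kappa_i^2}{\la_i}\Big),\qquad
 r(p)=\frac1{200\,S\,\Gamma(p)} .
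\]
These can be computed in $\poly(S)$ operations. The \emph{leading pair} of $I_i$
consists of two terms of least depth, ties being broken arbitrarily.

\begin{lem}\label{pairs}
Every non-leading pair in $I_i$ satisfies
$\|\dot y_\al-\dot y_{\al'}\|\geq\la_i$, and
\[
 \kappa_i\leq\sum_{\text{\rm non-leading }\{\al,\al'\}\subset I_i}
 \frac{\|\dot y_\al-\dot y_{\al'}\|}{\max(\ell_\al,\ell_{\al'})} .
\]
In particular, $\Gamma\geq1/\max_\al\ell_\al>0$.
\end{lem}
\begin{proof}
Let $\{o,o'\}$ be the leading pair, with $\ell_o=1$. In a non-leading pair we may
assume $\al\notin\{o,o'\}$. Choose $\beta\in\{o,o'\}\setminus\{\al'\}$, and let
$\xi_\al=\la_i$, $\xi_\beta=-\la_i\e^{y_\al-y_\beta}$, the other entries being
zero. Then $\|\xi\|=1$ and $\dot z(\xi)=0$ by (\ref{linear}), so
$(\dot y_\al-\dot y_{\al'})(\xi)=\la_i$.

For the leading pair, $\sum_\al\e^{y_\al}(\dot y_\al-\dot y_o)=0$ gives
\[
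 \|\dot y_{o'}-\dot y_o\|\leq\sum_{\al\neq o,o'}\e^{\ell_{o'}-\ell_\al}
 \|\dot y_\al-\dot y_o\|\leq\ell_{o'}\sum_{\al\neq o,o'}
 \frac{\|\dot y_\al-\dot y_o\|}{\ell_\al},
\]
because $\ell\e^{-\ell}$ decreases for $\ell\geq1$. Finally, a non-leading pair
exists since $S>2n$.
\end{proof}

\section{Continuation along the degeneration}

We first bound the cost of following a zero by an integral of $\Gamma$. We then
estimate the mean of $\Gamma$, and locate the zeros near the tropical limit.

\subsection{Charts on the solution variety}

Let $p=(c,z)$ be regular. In each $I_i$ fix a term $o$ of depth $1$, and put
$t_\al=\e^{y_\al-y_o}$ and $h_\al=\dot y_\al-\dot y_o$. Define
\[
 E_i(\xi)=\sum_{\al\in I_i}t_\al\e^{h_\al(\xi)},\qquad
 \nu_i(\xi)=\log\big(1-E_i(\xi)\big).
\]
Let $\nu(\xi)\in\C^\I$ have the entry $\nu_i(\xi)$ at the chosen term of $I_i$, and
zeros elsewhere. By construction,
\[
 \Psi_p(\xi)=\big(c+\xi+\nu(\xi),\ z+\dot z(\xi)\big)
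\]
lies on $\Sigma$. It is the linear prediction of the zero, with the error absorbed
into one coefficient of each equation.

\begin{lem}\label{chart}
Let $r=r(p)$. On the ball $\|\xi\|\leq2r$, the map $\Psi_p$ is holomorphic, its
values are regular points, and the following hold.
\begin{itemize}
\item[(i)] $\|\nu(\xi)\|\leq0.03\,\|\xi\|^2/r$ and $\|\dd\nu\|\leq\frac14$.
\item[(ii)] If $\|c^*-c\|\leq\frac32r$, there is exactly one $\xi$ in the ball with
$\Psi_p(\xi)$ lying over $c^*$. It depends continuously on $c^*$, and
$\|\xi\|\leq\frac43\|c^*-c\|$.
\item[(iii)] At $p'=\Psi_p(\xi)$ one has $|\ell'_\al-\ell_\al|\leq\ell_\al/100$ and
$\frac13\Gamma(p)\leq\Gamma(p')\leq3\Gamma(p)$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $\|\xi\|\leq4r$ and $x=\kappa_i\|\xi\|\leq1/(50S)$. Then
$|h_\al(\xi)|\leq x\ell_\al$ and $|t_\al|=\e^{1-\ell_\al}$. Since $\sum t_\al=0$
and $\sum t_\al h_\al=0$,
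\[
 |E_i|=\Big|\sum_\al t_\al(\e^{h_\al}-1-h_\al)\Big|
 \leq\frac{x^2}2\sum_\al\ell_\al^2\,\e^{1-\ell_\al/2}\leq3Sx^2 .
\]
Hence $|\nu_i|\leq6S\kappa_i^2\|\xi\|^2$, and
$\|\nu\|\leq6S\Gamma\|\xi\|^2=0.03\,\|\xi\|^2/r$. For $\|\xi\|\leq2r$, Cauchy's
estimate on the ball of radius $2r$ about $\xi$ gives
\begin{equation}\label{dnu}
 \|\dd\nu_i\|\leq48S\kappa_i^2r\leq\frac{\kappa_i^2}{4\Gamma}
 \leq\frac14\min(\kappa_i,\la_i).
\end{equation}
This proves (i). It also shows that $\mathrm{id}+\dd\nu$ is invertible, so the
projection $\Sigma\to\C^\I$ has surjective differential at $\Psi_p(\xi)$. That
point is therefore regular.

(ii) By (i), the map $\xi\mapsto c^*-c-\nu(\xi)$ sends the ball to itself and
contracts distances by the factor $\frac14$.

(iii) Now $x\leq1/(100S)$ and $|\nu_i|\leq x$. Subtract $y_o+\dot y_o(\xi)$ from all
the $y'_\al$, $\al\in I_i$. The real part of each result is within $x\ell_\al$ of
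$1-\ell_\al$, so their maximum lies in $[-x,x]$. Thus
$|\ell'_\al-\ell_\al|\leq2x\ell_\al\leq\ell_\al/100$.

For a pair in $I_i$, the form $\dd Y_{p'}\circ(\mathrm{id}+\dd\nu)-\dd Y_p$ is
either $0$ or $\pm\dd\nu_i$. By (\ref{dnu}),
\[
 \tfrac45\big(\|\dd Y_p\|-\tfrac14\kappa_i\big)\leq\|\dd Y_{p'}\|
 \leq\tfrac43\big(\|\dd Y_p\|+\tfrac14\kappa_i\big).
\]
Depths are at least $1$, so $\kappa_i'/\kappa_i$ lies between
$\frac35\cdot\frac{100}{101}>3^{-1/2}$ and $\frac53\cdot\frac{100}{99}<3^{1/2}$.
\end{proof}

\begin{dfn}
A regular point $p=(c,z)$ is an approximate zero of $c^*$ if
$\theta:=\|c^*-c\|/r(p)\leq\frac12$. Its associated zero is the point $(c^*,z^*)$
given by Lemma \ref{chart}(ii). The Newton step from $p$ towards $c^*$ is
$\Psi_p(c^*-c)$.
\end{dfn}

A path in $\C^\I$ has at most one lift through regular points with a given initial
point. The associated zero is the end of the lift of the segment $[c,c^*]$ which
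starts at $p$.

\begin{prop}\label{track}
Let $c(s)$ be an affine path on a compact interval, with
$\|\dd c/\dd s\|\leq2$, and let an approximate zero of its initial point be given.
Repeatedly advance $s$ by $r(p)/4$, or to the end of the interval if that is
closer, and replace the current point $p$ by the Newton step towards the new $c(s)$.

Then $p$ is always an approximate zero of $c(s)$, and its associated zeros lie on
one continuous path $p(s)$ of regular points over $c(s)$. Over each step, except
possibly the last, the integral of $\Gamma(p(s))$ is at least $1/(2400S)$.
\end{prop}
\begin{proof}
During a step from $p=(c,z)$ we have $\|c(s)-c\|\leq r=r(p)$. Lemma
\ref{chart}(ii) continues the associated zero over the step, and
$\Gamma(p(s))\geq\Gamma(p)/3$ there. The integral over a full step is therefore at
least $r\Gamma(p)/12=1/(2400S)$.

The new point $p'=(c',z')$ satisfies
$\|c'-c(s)\|\leq0.03\,r\leq0.09\,r(p')$, so it is an approximate zero. It lies on
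the branch of Lemma \ref{chart}(ii), whose domain contains the segment
$[c',c(s)]$. Hence its associated zero is $p(s)$.
\end{proof}

\begin{lem}\label{refine}
Let $p$ be an approximate zero of $c^*$. The Newton step towards $c^*$ preserves
the associated zero and replaces $\theta$ by at most $\theta^2$. Moreover,
\[
 |z-z^*|_\infty\leq2nQ\Lambda\,\theta\max_\al\ell_\al .
\]
\end{lem}
\begin{proof}
The first statement follows as above, since $\theta'\leq0.09\,\theta^2$. Write
$\ell=\max\ell_\al$ and $z^*-z=\dot z(\xi)$ with $\|\xi\|\leq\frac43\theta r$. For
any pair of terms in one equation,
$|\dd Y(\xi)|\leq\Gamma\ell\|\xi\|\leq\theta\ell$. Also $r\leq\ell/200$ by Lemma
\ref{pairs}, so $|\xi_\al-\xi_{\al'}|\leq\Lambda\theta\ell$. Hence
$|\langle a_\al-a_{\al'},\dot z(\xi)\rangle|\leq2\Lambda\theta\ell$. Apply Cramer's
rule to the vectors $b_i$ of any basis.
\end{proof}

\subsection{Mean energy in the degenerating metric}

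The next estimate sees a toric metric only through its area.

\begin{lem}\label{area}
Let $\beta\in I_i$, and let $Y=y_\al-y_{\al'}$ for a pair in $I_j$. Fix all
coefficients except $c_\beta$. For every measurable $\phi\geq0$,
\[
 \int_\CC\ \sum_{\rm regular\ zeros}
 \Big|\frac{\partial Y}{\partial c_\beta}\Big|^2\phi(\re Y)\,\dd A(c_\beta)
 \ \leq\ 2\pi V_{ij}\int_\R\phi ,
\]
where the derivative is taken along $\Sigma$ and $\dd A$ is Lebesgue measure.
\end{lem}
\begin{proof}
The regular pairs $(c_\beta,z)\in\CC\times\CC^n$ form a Riemann surface with local
coordinate $c_\beta$. The left hand side is its area for the pull-back of
$\phi\,\dd A$ by $Y$. By the area formula, it suffices to show that each
$Y_0\in\CC$ has at most $V_{ij}$ preimages at which $\dd Y\neq0$. Such a preimage
is an isolated solution $(c_\beta,z)$ of the $n$ equations together with $Y=Y_0$.

Suppose that $\beta\notin\{\al,\al'\}$. Near a solution, the $i$-th equation
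expresses $c_\beta$ as a holomorphic function of $z$. So $z$ determines the
solution, and is an isolated zero of the other $n-1$ equations and the binomial
$\e^{y_\al}-\e^{Y_0}\e^{y_{\al'}}$. The binomial is supported in $A_j$, and
Bernstein's theorem gives the bound $V_{ij}$.

If $\beta\in\{\al,\al'\}$, then $j=i$, and the equation $Y=Y_0$ expresses $c_\beta$
through $z$. Substitution turns the term $\beta$ into a constant multiple of the
other term of the pair. The $i$-th equation remains supported in $A_i$, and the
bound is $V=V_{ii}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcond}]
Put $\tau=s+1/\Lambda$ and $B=4\pi\varrho S^2$, and consider a pair in $I_j$. By
the Cauchy--Schwarz inequality,
$\|\dd Y\|^2\leq S\sum_i\sum_{\beta\in I_i}\la_i^2|\partial Y/\partial c_\beta|^2$.
In the summand indexed by $\beta$, integrate first over $c_\beta$ and use Lemma
\ref{area}. Since $\la_i/(1+s\la_i)\leq1/\tau$ and $\la_iV_{ij}\leq2\la_jV$, we get
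\begin{equation}\label{energy}
 \E\sum_{\rm regular\ zeros}\frac{\|\dd Y\|^2}{\la_j}\,\phi(\re Y)
 \leq\frac{BV}\tau\int_\R\phi .
\end{equation}

We now take the metric (\ref{phi}) with $L=1+\Lambda\tau=2+\Lambda s$. Let
$\ell=\max(\ell_\al,\ell_{\al'})$. As $\ell\geq1+|\re Y|$, we have
$\ell^{-2}\leq\min(1/\ell,L/\ell^2)\leq\phi_L(\re Y)$. We claim that every
non-leading pair satisfies
\[
 \frac{\|\dd Y\|}\ell\leq\frac1\tau+\frac{\|\dd Y\|^2}{\la_j}\,\phi_L(\re Y).
\]
For $\ell\leq L$, this follows from $\|\dd Y\|\geq\la_j$ (Lemma \ref{pairs}). For
$\ell>L$, apply $X\leq\la_j/L+LX^2/\la_j$ to $X=\|\dd Y\|/\ell$, and note that
$\la_j/L\leq1/\tau$.

The claim and Lemma \ref{pairs} bound $\kappa_j$, while $\ell^{-2}\leq\phi_L$
bounds $\kappa_j^2/\la_j$. Together,
\[
 \Gamma\leq\sum_j\ \sum_{\{\al,\al'\}\subset I_j}
 \Big(\frac1\tau+\frac{2\|\dd Y\|^2}{\la_j}\,\phi_L(\re Y)\Big).
\]
There are at most $S^2/2$ pairs and at most $V$ regular zeros. By (\ref{phi}) and
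(\ref{energy}),
\[
 \E\sum\Gamma\leq\frac{S^2V}{2\tau}\big(1+4B(1+\log L)\big)
 \leq\frac{5S^2BV\log L}\tau,
\]
where we used $L\geq2$ and $B\geq36\pi$. Since $20\pi<63$, the theorem follows.
\end{proof}

\begin{rem}
The metric has to move with $s$ for this argument to work. For fixed $L$, the term
$\la_j/L$ does not decay, and its integral up to the exponentially large time $T$
used below is exponential. For $L=\infty$, the area is infinite.
\end{rem}

\subsection{Zeros near the tropical limit}\label{start}

The \emph{binomial zeros} of a system $c$ at a basis $\si$ are the points
$z\in\CC^n$ with $\e^{y_{\al_i}}+\e^{y_{\al'_i}}=0$ for all $i$. They are given by
\[
 \langle b_i,z\rangle=c_{\al_i}-c_{\al_i'}+\pi\ii(1+2k_i),\qquad i=1,\dots,n,
\]
where $k$ runs through $\Z^n$ modulo the image of the matrix with rows $b_i$. Their
number is the multiplicity of $\si$. With the Hermite normal form \cite{GLS}, they
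can be listed, or sampled uniformly, at polynomial cost each. Put $M=9+2\log S$.

\begin{lem}\label{binomial}
Suppose that $g_\al(\re c)\leq-M'\|g_\al\|$ for all $\al\notin\si$, where
$M'\geq M$. Let $z$ be a binomial zero of $c$ at $\si$. Change the coefficients of
the terms $\al_i$ so that $z$ becomes an exact zero. The resulting point $p$ is an
approximate zero of $c$. Its associated zero satisfies $|z^*-z|=O(\e^{-M'})$, with
a constant depending only on the supports and the weights.
\end{lem}
\begin{proof}
Before the change, put $t_\al=\e^{y_\al-y_{\al_i}}$ for $\al\in I_i$. Then
$t_{\al_i'}=-1$. Since $\re z=w_\si(\re c)$, we have
$|t_\al|\leq\e^{-M'\|g_\al\|}$ for $\al\notin\si$. The change adds
$\log(1-\sum_{\al\in I_i\setminus\si}t_\al)$ to $c_{\al_i}$, so its norm is at most
$2S\e^{-M'}$. At $p$ we have $\ell_\al\geq M'\|g_\al\|$ for $\al\notin\si$.

Let $(\xi,w)$ be tangent to $\Sigma$ at $p$, and put
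$h_\al=\xi_\al-\xi_{\al_i}+\langle a_\al-a_{\al_i},w\rangle$. The tangency condition
is $h_{\al'_i}=\sum_{\al\in I_i\setminus\si}t_\al h_\al$. Let $\tilde\xi$ have the
entries $h_{\al'_i}$ at the terms $\al_i'$, and zeros elsewhere. Then
$w=w_\si(\xi-\tilde\xi)$, and $h_\al=g_\al(\xi-\tilde\xi)$ for $\al\notin\si$. As
$g\e^{-M'g}\leq\e^{-M'}$ for $g\geq1$,
\[
 \|\tilde\xi\|\leq\max_i|h_{\al_i'}|\leq S\e^{-M'}\|\xi-\tilde\xi\|
 \leq\tfrac12\big(\|\xi\|+\|\tilde\xi\|\big).
\]
Hence $\|\tilde\xi\|\leq\|\xi\|$. So $p$ is regular, and the operator norm of
$\dot z$ is at most twice that of $w_\si$.

It also follows that $|h_{\al'_i}|\leq\|\xi\|$, and that
$|h_\al|\leq2\|g_\al\|\|\xi\|\leq\ell_\al\|\xi\|$ for $\al\notin\si$. Thus
$\kappa_i\leq2$, $\Gamma(p)\leq6$ and $r(p)\geq1/(1200S)$. Since
$\e^{M}\geq4800S^2$, the point $p$ is an approximate zero. The last statement
follows from Lemma \ref{chart}(ii).
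\end{proof}

\begin{dfn}
A start datum consists of balanced weights, a lift $\bar v$ with $\|\bar v\|\leq1$,
a number $\de\in(0,1]$, and a set of mixed cells of $\bar v$, each of margin at
least $\de$, whose multiplicities add up to $V$.
\end{dfn}

Given a start datum and an input $c$, draw independent $v_\al$ uniformly from
$[0,\la_i]$, for $\al\in I_i$. Put $T=(\|\re c\|+1+M)/\de$. We follow the two
segments
\begin{equation}\label{legs}
 \begin{aligned}
 c^1(s)&=c-T\bar v-sv, &&s\text{ increasing from }1\text{ to }T,\\
 c^2(s)&=c-s(\bar v+v), &&s\text{ decreasing from }T\text{ to }0 .
 \end{aligned}
\end{equation}
The second is the polyhedral homotopy of \cite{HS} for the lift $\bar v+v$. The
first spares us from computing the cells of this random lift.

For every cell of the datum,
\[
 g_\al(\re c^1(1))\leq\|g_\al\|\big(\|\re c\|+1-T\de\big)=-M\|g_\al\| .
\]
So Lemma \ref{binomial} provides $V$ approximate zeros of $c^1(1)$. A \emph{run}
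starts at one of them and follows (\ref{legs}) as in Proposition \ref{track}. It
then makes Newton steps towards $c$ until the error bound of Lemma \ref{refine} is
at most $\ep$.

\begin{prop}\label{runs}
For $(\rho,H)$-random coefficients, almost surely all $V$ runs terminate, and their
associated zeros are the $V$ zeros of the system. The expected number of Newton
steps, averaged over the runs, is
\[
 O\Big(\rho^2S^5\log^2\frac{\Lambda SH}\de+\log\log\frac Q\ep\Big).
\]
\end{prop}
\begin{proof}
We first show that the $V$ initial associated zeros are distinct. Replace $T$ by a
parameter $T'\geq T$ in $c^1(1)$. A binomial zero $z$ at $\si$ then moves along
$z-(T'-T)w_\si(\bar v)$. By Lemma \ref{binomial} it keeps defining an approximate
zero. Its associated zero is regular, and moves continuously by Lemma
\ref{chart}(ii). The distance between the two tends to $0$ as $T'\to\infty$.

Binomial zeros of one cell stay a fixed positive distance apart. Those of different
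cells diverge, because $w_\si(\bar v)$ determines $\si$. So the associated zeros are
distinct for large $T'$. By uniqueness of lifts they are distinct for $T'=T$, and
they remain distinct along (\ref{legs}) for as long as they are followed.

By Proposition \ref{track}, the total number of steps of all runs along
(\ref{legs}), finite or not, is therefore at most
\begin{equation}\label{count}
 2V+2400S\Big(\int_1^T\sum_{c^1(s)}\Gamma\,\dd s
 +\int_0^T\sum_{c^2(s)}\Gamma\,\dd s\Big),
\end{equation}
where each sum is over the regular zeros of the indicated system.

For $s\leq1$, the coordinates of $c^2(s)$ are independent, with densities at most
\[
 \rho\min\Big(\rho,\frac1{s\la_i}\Big)\leq\frac{2\rho^2}{1+s\la_i}.
\]
For $s\geq1$, condition on $\re c$, which fixes $T$. The coordinates of $c^1(s)$,
and likewise those of $c^2(s)$, are then independent, with densities at most
$\rho/(s\la_i)\leq2\rho^2/(1+s\la_i)$. In both cases Theorem \ref{thcond} applies
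with $\varrho=2\rho^2$. Now
\[
 \int_0^T\frac{\log(2+\Lambda s)}{s+1/\Lambda}\,\dd s\leq\log^2(3+\Lambda T),
\]
the right hand side is concave in $T$, and $\E\,T\leq6SH/\de$. Hence (\ref{count})
has expectation $O\big(V\rho^2S^5\log^2(\Lambda SH/\de)\big)$. In particular, almost
surely every run reaches $c$. We obtain $V$ distinct zeros, and almost surely there
are no others.

It remains to count the final steps. Initially all depths are at most
$3TSQ\Lambda$, and each Newton step at most doubles them. Consider a run with $N$
steps along (\ref{legs}). After $k$ further steps, the error bound of Lemma
\ref{refine} is at most $6nSQ^2\Lambda^2T\,2^{N+k-2^k}$. This is below $\ep$ for
some $k=O\big(\log(N+\log(SQ\Lambda T/\ep))\big)$, whose mean is within the stated
bound.
\end{proof}

\section{Tropical curves and the algorithms}

\subsection{Mixed cells from a small tropical curve}

Call the supports \emph{indecomposable} if $\dim\sum_{k\in K}P_k>|K|$ for every
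non-empty proper subset $K\subset\{1,\dots,n\}$. In that case all $V_{ij}$ are
positive, by the criterion recalled in Section \ref{prelim}.

For a generic lift, let $X_i\subset\R^n$ be the set of points at which every $I_k$
with $k\neq i$ has at least two active terms. By genericity it is a graph, possibly
with unbounded edges. Along an open edge, each of these $I_k$ has exactly two active
terms. At a \emph{vertex of type $j$}, the set $I_j$ has three and the others have
two. Three edges meet there, obtained by dropping one of the three terms. Every
mixed cell corresponds to a point on an open edge of $X_i$.

\begin{lem}\label{curve}
For indecomposable supports and a generic integral lift, every $X_i$ is connected,
and some $X_i$ has at most $2nV$ vertices.
\end{lem}
\begin{proof}
For $n=1$ we have $X_1=\R$. Otherwise we work over the field of complex Puiseux
series and use three known results.
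\begin{itemize}
\item[(a)] If the sum of any $m\geq1$ of their Newton polytopes has dimension
greater than $m$, then generic Laurent polynomials with given supports define an
irreducible subvariety of the torus \cite{Kh,Yu}.
\item[(b)] If the tropicalizations of two subvarieties meet in the expected
dimension, their intersection is the tropicalization of the intersection \cite{OP}.
\item[(c)] The tropicalization of an irreducible variety is connected
\cite{EKL,CP}.
\end{itemize}
Coefficient vectors with valuation $v$ are Zariski dense, so we can choose one to
which (a) applies for the equations $k\neq i$. (Among terms of one equation with
equal exponents, keep only the one with the smallest lift; the others are never
active.) By genericity of $v$ and repeated use of (b), the resulting curve has
tropicalization $X_i$. This is connected by (c).

For $j\neq i$, apply the formula for mixed volumes in Section \ref{lifts} to
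$V_{ij}$. Only the vertices of type $j$ of $X_i$ contribute, and
\begin{equation}\label{vij}
 V_{ij}=\sum_{\text{vertices of type }j}|\det| ,
\end{equation}
where the determinant is formed from two edges of the active triangle in $I_j$ and
the active segments in the $I_k$, $k\neq i,j$. Each summand is a positive integer.
So $X_i$ has at most $\sum_jV_{ij}$ vertices. Balanced weights exist by Lemma
\ref{fenchel}. If $\la_i$ is the largest of them, then $V_{ij}\leq2V$ for all $j$.
\end{proof}

We reduce to the indecomposable case by a block triangular decomposition, a device
also used in \cite{BRSY}.

\begin{proof}[Proof of Theorem \ref{thcells}]
\emph{Decomposition.} Since $V>0$, a basis $\si_0$ exists. One is found in
polynomial time by matroid intersection \cite{GLS}; let $b_1,\dots,b_n$ be its
vectors. Translate each support so that it contains $0$, which does not change the
relations or maximal minors of the Cayley matrix. Draw an arrow $j\to k$ if some
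point of $A_j$ has a non-zero $b_k$-coordinate. Order the strongly connected
components $K_1,\dots,K_m$ so that no arrow points to a later component.

Let $W_l$ be the span of the $b_k$ with $k\in K_1\cup\dots\cup K_l$. It contains
$A_j$ for $j\in K_l$. The images of these $A_j$ in the lattice
$(\Z^n\cap W_l)/(\Z^n\cap W_{l-1})$, with repetitions, form the $l$-th
\emph{diagonal system}. It is indecomposable, because an arrow leads from every
non-empty proper subset of $K_l$ to the rest of $K_l$.

In a lattice basis adapted to the $W_l$, the Cayley matrix is block triangular, and
its diagonal blocks are the Cayley matrices of the diagonal systems. A choice of
pairs is thus a basis if and only if it is one in each diagonal system. Completing
by columns of $\si_0$ shows that the maximal minors of the diagonal blocks are at
most $Q$.

Number the terms component by component, and within each component put those of
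$\si_0$ first. Let $v$ be the lexicographic lift. For any basis and a term $\al$ in
component $l$, the form $g_\al$ involves only the components up to $l$. Its part in
component $l$ is the corresponding form of the diagonal system. The sign of
$g_\al(v)$ is that of the last non-zero coefficient, which belongs to this part.
Therefore the mixed cells of $v$ are exactly the products of mixed cells of the
diagonal systems. Also $\si_0$ is a mixed cell, since for $\si_0$ the last non-zero
coefficient of $g_\al$ is the coefficient $1$ at $\al$.

\emph{Enumeration.} Consider the $l$-th diagonal system, with mixed volumes
$V^{(l)}$ and $V^{(l)}_{ij}$. The cell $\si_0$ gives an edge of each of its curves
$X_i$, $i\in K_l$. Explore all these curves by breadth-first search, one edge of
each in turn, and stop when one of them, say $X_{i_l}$, is exhausted. The end points
of an edge, and the mixed cells on it, are found by comparing $S$ affine functions
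on a line, at polynomial cost.

By Lemma \ref{curve}, we stop after $O(nV^{(l)})$ rounds, and have then seen all of
$X_{i_l}$. This gives all mixed cells of the diagonal system and hence $V^{(l)}$. By
(\ref{vij}), it also gives all $V^{(l)}_{i_lj}$. Since $V=\prod_lV^{(l)}$, the cost
of these searches, and of listing the at most $V$ products of cells, is
$V\cdot\poly(S,\log D)$.

\emph{Weights.} Put $\la_j=Q^{2l}V^{(l)}_{i_lj}$ for $j\in K_l$. Let $i\in K_l$ and
$j\in K_{l'}$. If $l'=l$, the product formula gives
$V_{ij}/V=V^{(l)}_{ij}/V^{(l)}$, and $\la_iV_{ij}\leq2\la_jV$ follows from Lemma
\ref{fenchel}. The same formula shows that $1\leq V^{(l)}_{ij}\leq Q$. If $l'<l$,
then $V_{ij}=0$, because $\dim W_{l'}+1$ of its entries lie in $W_{l'}$. If $l'>l$,
then $\la_iV_{ij}\leq Q^{2l+2}\leq\la_j$. So the weights are balanced.
\end{proof}

\subsection{Computing all zeros}

\begin{proof}[Proof of Theorem \ref{thall}]
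Theorem \ref{thcells} and (\ref{margin}) provide a start datum at cost
$V\cdot\poly(S,\log D)$, with $\log\Lambda$ and $\log(1/\de)$ bounded by
$\poly(S,\log D)$. Perform all $V$ runs. Each initial point and each Newton step has
polynomial cost, so Proposition \ref{runs} gives the result.
\end{proof}

\subsection{Computing one zero from the moment polytope}

For a single zero, it suffices to choose one run nearly uniformly. As in
\cite{BFMN}, we look at the tropical limit inside the polytope, through the
Legendre transform. There the zeros are distributed according to Lebesgue measure,
which can be sampled.

\begin{proof}[Proof of Theorem \ref{thone}]
After renumbering, write $P_i=d_iP+u_i$, with $P=P_1$ and rational $d_i\geq1$. These
data, and the vertices of $P$, are found by linear programming. We have
$V=n!\Vol(P)\prod d_i$ and $V_{ij}=Vd_j/d_i$, so the weights $\la_i=d_i$ are
balanced.

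Number the vertices of $P$ by $q\mapsto m(q)\in\{1,\dots,S\}$, and put
\[
 X_q(x)=\langle q,x\rangle-(3Q)^{m(q)} .
\]
As in Section \ref{lifts}, the vertices maximizing $X_q(x)$ are affinely
independent for every $x$. They span the simplices of a triangulation of $P$, on
which the Legendre transform of $\max_qX_q$ is affine. For an $n$-simplex $\Delta$
of this triangulation, let $x_\Delta$ be the point where its vertices attain the
maximum. By Cramer's rule, all other $X_q(x_\Delta)$ are smaller by at least $1/Q$.

Let $\eta=1/(3n^2SQ^2)$. Give the term of $I_i$ with exponent $d_iq+u_i$ the lift
$d_i\big((3Q)^{m(q)}-\eta\,i\,m(q)\big)$. Give each term whose exponent is not a
vertex a lift exceeding all of these by $1$, so that it is never active. The active
terms of $I_i$ then correspond to the maximizers of $X_q(x)+\eta\,i\,m(q)$.

Let $q_0,\dots,q_n$ be the vertices of $\Delta$, in increasing order of $m$. Define
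$x$ by
\[
 X_{q_k}(x)-X_{q_{k-1}}(x)=-\eta\,k\,\big(m(q_k)-m(q_{k-1})\big),\qquad k=1,\dots,n.
\]
From $q_{k-1}$ to $q_k$, the quantity $X_q(x)+\eta\,i\,m(q)$ changes by
$\eta(i-k)(m(q_k)-m(q_{k-1}))$. So among the vertices of $\Delta$ it is largest
exactly at $q_{i-1}$ and $q_i$. Between $x_\Delta$ and $x$, each $X_q-X_{q_0}$
changes by at most $n^2SQ\eta$. Since $n^2SQ\eta+nS\eta<1/Q$, the other vertices of
$P$ remain inactive.

We obtain a mixed cell $\si_\Delta$ with $b_i=d_i(q_i-q_{i-1})$, of multiplicity
$V\Vol(\Delta)/\Vol(P)$. These multiplicities add up to $V$. Clearing denominators
and using (\ref{margin}), we get a start datum with $\log\Lambda$ and $\log(1/\de)$
bounded by $\poly(S,\log D)$. We do not list its cells.

A rational polytope can be sampled, within total variation distance $\gamma$ of the
uniform law, in time polynomial in its bit length and $\log(1/\gamma)$
\cite{GLS,LV}. Draw $\mu\in P$ in this way, with $\gamma=1/Q$. A simplex
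$\Delta\ni\mu$ is found by maximizing $\langle\mu,x\rangle-\max_qX_q(x)$. This is a
linear program with an integral constraint matrix, and it can be solved in a number
of arithmetic operations polynomial in the bit length of that matrix \cite{VY}.

Each $\Delta$ has relative volume at least $1/Q$, so it is selected with probability
at most $2\Vol(\Delta)/\Vol(P)$. Choose a binomial zero at $\si_\Delta$ uniformly, and
perform its run. Given $c$ and $v$, each of the $V$ runs is chosen with probability
at most $2/V$. The expected number of steps is therefore at most twice the average
in Proposition \ref{runs}.
\end{proof}

\subsection{Relation to other aspects of sparse solving}\label{other}

Homothety was used in Theorem \ref{thone} only to construct a start datum and to
sample its cells in proportion to their multiplicities. The conclusion holds for any
class of supports for which this can be done in polynomial time, even up to a
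polynomial factor in the probabilities. For arbitrary polytopes, this sampling
question is closely related to the approximation of mixed volumes, and we leave it
open.

Our bounds for continuation count operations on real numbers. We have not analyzed
the precision needed in floating point arithmetic, and we have not tried to optimize
the exponent of $S$. Both algorithms use random choices. It would be interesting to
know whether these can be extracted from the input, as is done for dense systems in
\cite{La}.

\end{document}
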